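\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\Ee}{\mathcal E_{\mathrm{euc}}}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\sI}{\mathsf I}
\newcommand{\sO}{\mathsf O}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\Lb}{\underline L}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}

\title[Polynomial bounds for energy critical waves]{Polynomial scattering bounds for energy critical waves on hyperbolic and Euclidean space}
\author{Claude}
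\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering norm of a solution to the defocusing quintic wave equation on $\Hp^3$, possibly with a repulsive potential, is bounded by a fixed power of its energy. Lawrie, Oh and Shahshahani had bounded it by an unspecified function of the energy. We also allow slowly decaying potentials and the endpoint mass, which gives scattering for the shifted equation without radial symmetry.

The main step is a polynomial bound on $\R^3$. It replaces the exponential bound of Tao and confirms a conjecture that he made in 2006. The proof is an induction on energy in which cutoffs and Lorentz boosts remove a fixed fraction of the energy at each step.
\end{abstract}

\maketitle

\section{Introduction}
Finite energy solutions of the defocusing quintic wave equation on $\R^3$ and on $\Hp^3$ are global and scatter. This paper is about how fast their scattering norm
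\[
\|u\|_{S(I)}:=\|u\|_{L^5_t(I;L^{10}_x)}
\]
can grow with the energy. We show that the growth is polynomial in both geometries.

\subsection{Results on hyperbolic space}
Let $r$ be the distance to a fixed origin in $\Hp^3$. Consider real solutions of
\begin{equation}\label{hyp}
u_{tt}-\Delta_{\Hp^3}u+\mu u+Vu+u^5=0,\qquad \vec u(0):=(u,u_t)(0)=(u_0,u_1),
\end{equation}
where
\begin{equation}\label{V}
\mu\ge-1,\qquad V\in C^\infty(\Hp^3),\qquad 0\le V\le C_V(1+r)^{-4},\qquad \p_rV\le0 .
\end{equation}
The energy space $\HH$ is the completion of $C_0^\infty\times C_0^\infty$ in the norm
\[
\|(f,g)\|_\HH^2=\int_{\Hp^3}\big(|\nabla f|^2+\mu f^2+g^2\big).
\]
It equals $H^1\times L^2$ if $\mu>-1$. It is larger in the \emph{shifted} case $\mu=-1$, where the spectral gap closes. The conserved energy is
\[
\E(\vec u)=\frac12\|\vec u\|_\HH^2+\int_{\Hp^3}\Big(\frac12Vu^2+\frac16u^6\Big).
\]

\begin{thm}\label{main}
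There is an absolute constant $\kappa$ with the following property. Assume \eqref{V} and let $(u_0,u_1)\in\HH$. Then \eqref{hyp} has a unique global solution with $\vec u\in C(\R;\HH)$ and $u\in S(I)$ for all compact $I$. It satisfies
\[
\|u\|_{S(\R)}\le C\big(1+\E(\vec u)\big)^{\kappa},\qquad C=C(\mu,C_V).
\]
Moreover, there are solutions $w^\pm$ of $w_{tt}-\Delta_{\Hp^3}w+\mu w=0$ such that $\|\vec u(t)-\vec w^\pm(t)\|_\HH\to0$ as $t\to\pm\infty$.
\end{thm}

Lawrie, Oh and Shahshahani \cite[Theorems 1.2, 1.3 and Remark 3]{LOS} proved this for $\mu>-1$ and compactly supported $V$, with an unspecified function of the energy on the right-hand side. For $\mu=-1$ and $V=0$, Shen \cite{Shen} proved scattering for radial data and left the general case open.

\subsection{The Euclidean result}
Concentrated hyperbolic waves are approximately Euclidean, so we must first treat the flat equation. Write $\Box=\p_t^2-\Delta$ and
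\[
e(u)=\frac12u_t^2+\frac12|\nabla u|^2+\frac16u^6,\qquad \Ee(\vec u)=\int_{\R^3}e(u)\,dx .
\]

\begin{thm}\label{euc}
There are absolute constants $C,\kappa$ such that the solution of $\Box u+u^5=0$ on $\R^{1+3}$ with any data in $\dot H^1\times L^2$ satisfies
\[
\|u\|_{L^4_tL^{12}_x}+\|u\|_{L^5_tL^{10}_x}+\|u\|_{L^8_{t,x}}\le C\big(1+\Ee(\vec u)\big)^\kappa .
\]
\end{thm}

To our knowledge, the best earlier bound in terms of the energy $E$ alone is Tao's estimate $C(1+E)^{CE^{105/2}}$. In the introduction of \cite{Tao}, where it is proved, a polynomial bound is tentatively conjectured. The growth cannot be slower than a power:

\begin{prop}\label{lower}
For each of the two equations and all large $E$, there is a solution with energy at most $E$ and $\|u\|_{S(\R)}\gtrsim E^{1/5}$.
\end{prop}

\begin{rem}
We do not determine the optimal exponent. The value of $\kappa$ could be computed from the proof, but it is large. For the $L^8_{t,x}$ norm on $\R^{1+3}$, a natural candidate for the sharp bound is $\iint u^8\lesssim E^{4/3}$ for $E\ge1$. Nothing better is possible. Indeed, if $\chi\in C_0^\infty$ equals $1$ on the unit ball and $\lambda$ is large, the data $(\lambda\chi,0)$ have energy $\simeq\lambda^6$. In the cone $|x|+|t|<1$ the solution is $\lambda U(\lambda^2t)$, with $U$ a periodic solution of $U''+U^5=0$, so $\iint u^8\gtrsim\lambda^8$.
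\end{rem}

\subsection{History and sources of the ideas}
Global regularity on $\R^3$ is due to Struwe \cite{Str} for radial data and to Grillakis \cite{Gri} in general, and Shatah and Struwe \cite{SS} treated the energy space. Scattering and a uniform bound by some function of the energy come from Bahouri--Shatah \cite{BS}, Bahouri--G\'erard \cite{BG} and Nakanishi \cite{Nak}. For radial solutions a polynomial bound follows from the Morawetz estimate \cite{Mor} and the radial Sobolev inequality; see \cite{GSV,Tao}. Bounds involving further norms of the solution are given in \cite{Dod,DL}.

Induction on energy was introduced by Bourgain \cite{Bou}. From Tao \cite{Tao} we borrow three devices:
\begin{itemize}
\item working at the smallest scale of concentration;
\item controlling Strichartz norms in a cone where the potential energy is small;
\item bounding the distant part of the Duhamel integral in $L^\infty$ by the energy flux.
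\end{itemize}
Kenig and Merle \cite{KM} used Lorentz transformations to lower the energy of a minimal counterexample. The multipliers in Section~\ref{sec:out} are variants of the Morawetz and dilation multipliers, arranged by incoming and outgoing energy as in Shen \cite{ShenIO}. The hyperbolic Morawetz estimate goes back to \cite{IS,ShSt,Shen,LOS}. Our treatment of the potential by local energy decay follows \cite{RS,LOS}.

What is new is the inductive step. In \cite{Tao} one bubble is removed, which lowers the energy by a negative power of $E$. We take instead the smallest ball that ever holds all but a fraction $\e$ of the energy. Near this ball, spacetime is covered by boundedly many small regions, each of which misses at least that fraction. Far from it, the energy is almost entirely outgoing. A small piece of an outgoing wave has almost null energy--momentum, so it has much smaller energy in a boosted frame. Since $\iint u^8$ is Lorentz invariant, the induction hypothesis applies to each piece in its own frame. The energy thus drops by a fixed factor at a bounded cost, and this gives a power.

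\subsection{Outline of the paper}
Section~\ref{sec:pre} collects standard tools. Part~\ref{p:euc} proves Theorem~\ref{euc}, in a form that allows a polynomially small forcing term. Section~\ref{sec:out} shows that a concentrated solution becomes outgoing, and Section~\ref{sec:ind} carries out the induction.

Part~\ref{p:hyp} treats hyperbolic space. In Section~\ref{sec:loc} we obtain a bound on time intervals of unit length by a conformal change of variables. In Section~\ref{sec:glob} we sum over these intervals, and we prove Proposition~\ref{lower}. The hyperbolic multiplier estimates are deferred to Section~\ref{sec:mor}.

\section{Preliminaries}\label{sec:pre}
On either space we write
\[
X=L^4_tL^{12}_x\cap L^5_tL^{10}_x\cap L^8_{t,x},\qquad N=L^1_tL^2_x .
\]
A norm over a spacetime set $K$, or over a time interval, is the norm of the function multiplied by the indicator of that set. H\"older's inequality gives
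\begin{gather}
\|u^5\|_N=\|u\|_S^5\le\|u\|_{L^8_{t,x}}^2\|u\|_{L^4L^{12}}^3,\label{H1}\\
\|u^5\|_N\le\|u\|_{L^\infty L^6}\|u\|_{L^4L^{12}}^4,\qquad
\|u\|_{L^8_{t,x}}^8\le\|u\|_{L^\infty L^6}^4\|u\|_{L^4L^{12}}^4.\label{H2}
\end{gather}

\subsection{Strichartz estimates and the qualitative theory}
On $\R^{1+3}$ one has the Strichartz estimate (see \cite{KT})
\begin{equation}\label{Str}
\|w\|_{X}\lesssim\|\nabla_{t,x}w(t_0)\|_{L^2}+\|\Box w\|_{N}.
\end{equation}
Call $K$ a \emph{dependence region} for the time $t_0$ if it contains, with each of its points, the solid light cone joining that point to $\{t=t_0\}$. By finite speed of propagation, \eqref{Str} remains true with $X(K)$ and $N(K)$ in place of $X$ and $N$. The data may then be replaced by any data that agree with them on $K\cap\{t=t_0\}$.

The next lemma, valid on either space, reduces matters to the $L^8_{t,x}$ norm.

\begin{lem}\label{up}
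Let $E\ge1$. Suppose that $\|u\|_{X(J)}$ is finite and at most $C(E^{1/2}+\|u\|_{S(J)}^5)$ for every compact $J\subset I$. Then
\[
\|u\|_{X(I)}\lesssim E^{1/2}\big(1+E^4\|u\|_{L^8_{t,x}(I)}^8\big).
\]
\end{lem}

\begin{proof}
Divide $I$ into $O(1+E^4\|u\|_{L^8}^8)$ intervals on which $\|u\|_{L^8}^2\le cE^{-1}$. On their subintervals, \eqref{H1} gives $\|u\|_X\le C(E^{1/2}+cE^{-1}\|u\|_X^3)$. If $c$ is small, a continuity argument yields $\|u\|_X\le2CE^{1/2}$ on each interval.
\end{proof}

We shall work with the forced equation
\begin{equation}\label{forced}
\Box u+u^5=F\qquad\text{on }\R^{1+3},
\end{equation}
whose solutions satisfy
\begin{equation}\label{drift}
\big|\Ee(\vec u(t))^{1/2}-\Ee(\vec u(t'))^{1/2}\big|\le\|F\|_N .
\end{equation}

\begin{thm}[\cite{SS,BG}]\label{qual}
If $\Ee(\vec u(t_0))\le E_0$ and $\|F\|_N\le1$, then \eqref{forced} has a unique global solution with $\|u\|_X\le C(E_0)$. It depends continuously in $X$ on $\vec u(t_0)\in\dot H^1\times L^2$ and $F\in N$. It is smooth if the data and $F$ are in $C_0^\infty$.
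\end{thm}

The cited papers treat $F=0$. For general $F$, divide $\R$ into $O_{E_0}(1)$ intervals on which $\|F\|_N$ is small, and apply \eqref{drift} and the standard perturbation lemma \cite{KM}, \cite[Lemma 6.3]{LOS} on each.

\subsection{Lorentz transformations}
Let $\Lambda$ range over the identity component of the Lorentz group, and let $|\Lambda|=|\Lambda^{-1}|\ge1$ be its Euclidean operator norm. Define
\[
\|F\|_*=\sup_\Lambda|\Lambda|^{-3}\|F\circ\Lambda\|_N .
\]
This norm is invariant under translations, time reversal, and the scaling $F\mapsto\lambda^{5/2}F(\lambda\,\cdot)$. It satisfies
\begin{equation}\label{star}
\|F\|_N\le\|F\|_*,\qquad\|F\circ\Lambda\|_*\le|\Lambda|^3\|F\|_* .
\end{equation}
For $\om\in\Sp^2$ put $\p_\om=\om\cdot\nabla$ and
\[
\E_\om(\vec v)=\int_{\R^3}\Big(\frac12(v_t+\p_\om v)^2+\frac12|\nabla v-\om\,\p_\om v|^2+\frac16v^6\Big)dx=\Ee(\vec v)+\int_{\R^3} v_t\,\p_\om v\,dx .
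\]
Thus $0\le\E_\om\le2\Ee$. This quantity is small for a wave that travels in the direction $\om$.

\begin{lem}\label{boost}
\begin{enumerate}
\item Let $v$ be a global smooth solution of \eqref{forced} with data and $F$ in $C_0^\infty$. Let $\om\in\Sp^2$ and $0<\theta\le1$. There is a boost $\Lambda$ with $|\Lambda|=\theta^{-1}$ such that $v\circ\Lambda$, which solves \eqref{forced} with forcing $F\circ\Lambda$, has $C_0^\infty$ data at $t=0$ of energy at most
\[
\theta^{-1}\E_\om(\vec v(0))+\theta\,\Ee(\vec v(0))+C\theta^{-1}\|F\|_N\|\nabla_{t,x}v\|_{L^\infty L^2}.
\]
\item For every $\Lambda$,
\[
\|w\circ\Lambda\|_S\lesssim|\Lambda|^{1/2}\big(\|\nabla_{t,x}w(0)\|_{L^2}+\|\Box w\|_N\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $e^\zeta=\theta^{-1}$, and let $\Lambda$ be the boost that maps $\p_t$ to $Y=\cosh\zeta\,\p_t+\sinh\zeta\,\p_\om$. Since $v$ is supported in a set $\{|x|\le|t|+R\}$, it has compact support on spacelike hyperplanes. Contract the stress--energy tensor of $v$ with $Y$. The resulting current has divergence $\pm F\,Yv$. Its flux through $\Lambda\{t=0\}$ is the energy of $v\circ\Lambda$ at time $0$. Its flux through $\{t=0\}$ is
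\[
\cosh\zeta\,\Ee+\sinh\zeta\int v_t\,\p_\om v\,dx=\tfrac12e^\zeta\E_\om+\tfrac12e^{-\zeta}\E_{-\om}.
\]
The divergence theorem gives the claim.

(2) If $\Box w=0$, the same computation shows that $\Lambda$ multiplies the free energy by at most $|\Lambda|$, and we apply \eqref{Str}. In general, Duhamel's formula bounds $|w|$ pointwise by $|w_L|+\int_\R|w_{t'}|\,dt'$. Here $w_L$ is the free wave with data $\vec w(0)$, and $w_{t'}$ is the free wave with data $(0,\Box w(t'))$ at time $t'$. Now use Minkowski's inequality.
\end{proof}

\part{Polynomial bounds on Euclidean space}\label{p:euc}
In this part all implicit constants are absolute. We prove the following statement, which contains Theorem~\ref{euc}.

\begin{thm}\label{eucF}
There are absolute constants $p$ and $C$ such that, if $E\ge1$, $\Ee(\vec u(0))\le E$ and $\|F\|_*\le E^{-4}$, the solution of \eqref{forced} satisfies
\[
\|u\|_{L^8_{t,x}}^8\le CE^p,\qquad\|u\|_X\le CE^{p+5}.
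\]
\end{thm}

The second bound follows from the first by \eqref{Str}, \eqref{drift} and Lemma~\ref{up}. Truncating $F$ and mollifying it in spacetime do not increase $\|F\|_*$. By Theorem~\ref{qual} we may therefore assume that the data and $F$ are in $C_0^\infty$.

For $E\ge1$, let $\CC(E)$ be the set of such smooth pairs $(u,F)$ for which $\|F\|_*\le E^{-4}$ and $\Ee(\vec u(t))\le E$ at some time $t$. Set
\[
\A(E)=\sup_{(u,F)\in\CC(E)}\iint_{\R^{1+3}}u^8\,dx\,dt .
\]
The class $\CC(E)$ and the integral are invariant under translations, time reversal and scaling. By \eqref{drift}, a pair in $\CC(E)$ has energy at most $E+3$ at all times.

\section{Concentrated solutions become outgoing}\label{sec:out}
In Part~\ref{p:euc}, $r=|x|$ and $\nabla_{\!\perp}u=\nabla u-u_r\,x/r$.

\begin{lem}\label{out}
Let $0<\e<1/4$, $\e E\ge1$ and $(u,F)\in\CC(E)$. Suppose that
\begin{equation}\label{conc}
\int_{r>1}e(u)(0,x)\,dx\le\e E .
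\end{equation}
For $k\ge1$ put $\tau_k=2^k/\e$ and
\[
D_k=\sup_{\tau_k\le t\le2\tau_k}\bigg\{\int_{r<4\tau_k}\Big[\Big(u_t+u_r+\frac ur\Big)^2+|\nabla_{\!\perp}u|^2+u^6\Big]dx+\int_{r<\tau_k/4}e(u)\,dx\bigg\}.
\]
Then $\sum_{k\ge1}D_k\lesssim\e E$.
\end{lem}

\begin{proof}
Let $\psi=ru$, $L=\p_t+\p_r$ and $\Lb=\p_t-\p_r$. Equation \eqref{forced} becomes
\[
\Lb L\psi=r^{-2}\Delta_{\Sp^2}\psi-r^{-4}\psi^5+rF.
\]
Define the following functions of $(t,r)$, where the integrals are over $\om\in\Sp^2$:
\begin{gather*}
\sI=\int(L\psi)^2,\qquad\sO=\int(\Lb\psi)^2,\\
\sP=\int\Big(\frac{|\nabla_\om\psi|^2}{r^2}+\frac{\psi^6}{3r^4}\Big),\qquad
\sQ=\int\Big(\frac{2|\nabla_\om\psi|^2}{r^2}+\frac{4\psi^6}{3r^4}\Big)\ge2\sP .
\end{gather*}
Since $\psi_r^2=r^2u_r^2+(ru^2)_r$, the density $\tilde e=\frac14(\sI+\sO+2\sP)$ has integral $\Ee$ over $(0,\infty)$, and for all $\varrho>0$
\begin{equation}\label{compare}
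\int_{r<\varrho}e(u)\,dx\le\int_0^\varrho\tilde e\,dr,\qquad\int_\varrho^\infty\tilde e\,dr\le\int_{r>\varrho}e(u)\,dx .
\end{equation}
Multiplying the equation by $2L\psi$ and by $2\Lb\psi$, we find
\[
\Lb\sI+L\sP=-\frac{\sQ}r+2\int rF\,L\psi,\qquad L\sO+\Lb\sP=\frac{\sQ}r+2\int rF\,\Lb\psi .
\]
For bounded Lipschitz functions $\alpha\ge\beta\ge0$ of $(t,r)$, let
\[
\M(t)=\int_0^\infty\big[\alpha(\sI+\sP)+\beta(\sO+\sP)\big]dr .
\]
At $r=0$ we have $\sP=0$ and $\sI=\sO=4\pi u(t,0)^2$. The boundary term in $\M'$ is therefore $-4\pi(\alpha-\beta)u(t,0)^2\le0$, and
\begin{equation}\label{mult}
\begin{aligned}
\M'(t)\le{}&\int_0^\infty\Big[(\Lb\alpha)\sI+(L\beta)\sO+\Big(L\alpha+\Lb\beta-\frac{2(\alpha-\beta)}r\Big)\sP\Big]dr\\
&+C\|\alpha(t)\|_{L^\infty}E^{1/2}\|F(t)\|_{L^2}.
\end{aligned}
\end{equation}
Note that $E^{1/2}\|F\|_N\le1\le\e E$. We use \eqref{mult} three times.

\smallskip\noindent\emph{Step 1: little energy is incoming at time $T=1/\e$.}
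On $[0,T]$ take
\[
\alpha=t+1+\min(r,t+1),\qquad\beta=(t+1-r)_+ .
\]
The integrand in \eqref{mult} vanishes for $r<t+1$ and is at most $2(\sI+\sP)$ for $r>t+1$. By \eqref{conc} and the energy inequality outside the cone, $\int_{r>t+1}e(u)\,dx\lesssim\e E$ for $t\ge0$. Hence \eqref{compare} gives $\M(T)\le\M(0)+CT\e E\lesssim E$. Since $\alpha\ge T$ at time $T$,
\[
\int_0^\infty(\sI+\sP)(T,r)\,dr\lesssim\e E .
\]

\noindent\emph{Step 2: an integrated estimate.}
For $t\ge T$ take $\alpha=1+r/(t+r)$ and $\beta=0$. Then
\[
\Lb\alpha=-\frac1{t+r},\qquad L\alpha-\frac{2\alpha}r\le\frac1{t+r}-\frac2r\le-\frac1{t+r}.
\]
Since $\M\ge0$, Step 1 implies
\begin{equation}\label{int}
\int_T^\infty\!\!\int_0^\infty\frac{\sI+\sP}{t+r}\,dr\,dt\lesssim\e E .
\end{equation}

\noindent\emph{Step 3: estimates at fixed times.}
Let $\tau=\tau_k$. Fix a Lipschitz function $0\le\phi\le1$ that equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$. For $\tau/2\le t\le2\tau$ take
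\[
\alpha=\frac{t-\tau/2}\tau\,\phi\Big(\frac r\tau\Big),\qquad\beta=\frac{(t-\tau/2-r)_+}\tau .
\]
Then $\alpha\ge\beta$, $L\beta=0$ and $\M(\tau/2)=0$. The derivatives of $\alpha$ and $\beta$ are $O(1/\tau)$ and vanish for $r>5\tau$. For $t\ge\tau$ we have $\alpha\ge1/2$ on $r\le4\tau$ and $\beta\ge1/4$ on $r\le\tau/4$. Thus \eqref{compare} and \eqref{mult} give
\[
D_k\lesssim\sup_{[\tau,2\tau]}\M\lesssim\int_{\tau/2}^{2\tau}\!\int_0^\infty\frac{\sI+\sP}{t+r}\,dr\,dt+E^{1/2}\|F\|_{N([\tau/2,2\tau])}.
\]
Sum in $k$ and use \eqref{int}.
\end{proof}

\section{Induction on energy}\label{sec:ind}
Theorem~\ref{eucF} will follow from this recursive inequality.

\begin{prop}\label{rec}
There are absolute constants $\e\in(0,1/4)$ and $E_0,C_1,C_2\ge2$ with the following property. Let $E\ge E_0$ and $(u,F)\in\CC(E)$, and let $I$ be a compact interval. Then there are finitely many numbers $\theta_k\in[E^{-1/2},(2C_1)^{-1}]$ such that $\sum_k\theta_k^{22}\le C_2$ and
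\begin{equation}\label{receq}
\int_I\int_{\R^3}u^8\,dx\,dt\le C_2\Big[\A\big((1-\tfrac\e2)E\big)+\sum_k\theta_k^{-4}\A(C_1\theta_kE)+E^{10}\Big].
\end{equation}
\end{prop}

\begin{proof}
The constant $C_1$ is determined in Step 3, independently of $\e$. We then choose $\e$ small, then $E_0$ large, and finally $C_2$. In particular $\e E_0\ge1$. Put $E'=(1-\e/2)E$. If the energy of $u$ is at most $E/2$ at some time, then $(u,F)\in\CC(E')$ and we are done. So assume that it always exceeds $E/2$.

We repeatedly solve \eqref{forced}, with the same $F$, from truncated data $\chi\vec u(t_0)$. Here $\chi$ is smooth, $0\le\chi\le1$ and $\|\nabla\chi\|_{L^3}\lesssim1$. Since $\|u\nabla\chi\|_{L^2}\lesssim\|u\|_{L^6}\lesssim E^{1/6}$,
\begin{equation}\label{cut}
\Ee(\chi\vec u(t_0))\le\int_{\operatorname{supp}\chi}e(u)(t_0,x)\,dx+CE^{2/3}.
\end{equation}
If $\chi=1$ on $B(x_0,\varrho)$, the new solution agrees with $u$ on the double cone
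\[
\mathcal D(t_0,x_0;\varrho)=\{|t-t_0|+|x-x_0|\le\varrho\}.
\]

\smallskip\noindent\emph{Step 1: the smallest scale of concentration.}
Let $R$ be the infimum of the radii $\varrho$ for which there is $(t_0,x_0)\in I\times\R^3$ with
\[
\int_{|x-x_0|>\varrho}e(u)(t_0,x)\,dx\le\e E .
\]
It is finite because $u(t)$ has compact support. It is positive because $e(u)$ is bounded on $I\times\R^3$ and the total energy exceeds $E/2$. After a rescaling and a translation, we may assume that $R=1/2$ and that \eqref{conc} holds. As $1/4<R$,
\begin{equation}\label{nonconc}
\int_{B(x_0,1/4)}e(u)(t_0,x)\,dx\le(1-\e)E+3\qquad\text{for all }(t_0,x_0)\in I\times\R^3 .
\end{equation}

\smallskip\noindent\emph{Step 2: the exterior and the core.}
Truncate $\vec u(0)$ by a function that vanishes for $r\le1$ and equals $1$ for $r\ge2$. By \eqref{conc} and \eqref{cut}, the result has energy at most $\e E+CE^{2/3}\le E'$. So the region $\{r\ge|t|+2\}$ contributes at most $\A(E')$ to the integral.

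Cover the region $\{t\in I,\ |t|\le2/\e,\ r\le|t|+2\}$ by $O(\e^{-4})$ double cones $\mathcal D(t_0,x_0;1/8)$ with $t_0\in I$. For each, take a cutoff equal to $1$ on $B(x_0,1/8)$ and supported in $B(x_0,1/4)$. By \eqref{nonconc} and \eqref{cut}, the truncated data have energy at most $(1-\e)E+3+CE^{2/3}\le E'$, if $E_0$ is large. So each cone contributes at most $\A(E')$.

By time reversal, it remains to treat $\{t\ge2/\e,\ r\le t+2\}$. This is the union of the blocks
\[
\Omega_k=\{\tau_k\le t\le2\tau_k,\ r\le t+2\},\qquad k\ge1,
\]
in the notation of Lemma~\ref{out}. Call $k$ \emph{active} if $D_k>c_0E^{-9}$, where $c_0$ is the small absolute constant fixed in Step 4. By Lemma~\ref{out} there are $O(E^{10})$ active indices.

\smallskip\noindent\emph{Step 3: active blocks.}
For active $k$, define
\[
\theta_k^2=\frac{D_k+1}E .
\]
Lemma~\ref{out} gives $E^{-1}\le\theta_k^2\lesssim\e$ and
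\[
\sum_{k\text{ active}}\theta_k^{22}\lesssim\sum_k(D_k/E)^{11}+E^{10}E^{-11}\lesssim1 .
\]
Fix $k$ and drop it from the notation. For $\e$ small we have $\theta\le1/32$. Cover $\Omega$ by $O(\theta^{-4})$ double cones $\mathcal D(t_0,x_0;\theta\tau)$ centered in $\Omega$, so that $|x_0|\le3\tau$.

Fix one of these cones. Let $\chi$ equal $1$ on $B(x_0,\theta\tau)$, be supported in $B=B(x_0,2\theta\tau)$, and satisfy $|\nabla\chi|\lesssim(\theta\tau)^{-1}$. Let $v$ be the solution with $\vec v(t_0)=\chi\vec u(t_0)$. Its energy is $O(E)$. We claim that for some $\om_0\in\Sp^2$,
\begin{equation}\label{null}
\E_{\om_0}(\vec v(t_0))\lesssim\theta^2E .
\end{equation}
Since $B\subset\{r<4\tau\}$, H\"older's inequality at time $t_0$ gives
\begin{equation}\label{cuterr}
\int_B\frac{u^2}{(\theta\tau)^2}\,dx\lesssim\Big(\int_Bu^6\,dx\Big)^{1/3}\le D^{1/3}\le D+1=\theta^2E .
\end{equation}
This controls every term in which a derivative falls on $\chi$. If $|x_0|\le\tau/8$, then $B\subset\{r<\tau/4\}$. The whole energy of $\vec v(t_0)$ is then $O(\theta^2E)$, and any $\om_0$ will do.

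If $|x_0|>\tau/8$, take $\om_0=x_0/|x_0|$. On $B$ we have $r\ge\tau/16$ and $|x/r-\om_0|\lesssim\theta$. Therefore
\[
|u_t+\p_{\om_0}u|+|\nabla u-\om_0\,\p_{\om_0}u|\lesssim\Big|u_t+u_r+\frac ur\Big|+|\nabla_{\!\perp}u|+\frac{|u|}\tau+\theta|\nabla u|.
\]
Now \eqref{null} follows from the definition of $D$ and from \eqref{cuterr}.

Translate $t_0$ to $0$ and apply Lemma~\ref{boost}(1). We obtain a boost with $|\Lambda|=\theta^{-1}$ such that $v\circ\Lambda$ has initial energy at most
\[
C\big(\theta^{-1}\theta^2E+\theta E+\theta^{-1}E^{-7/2}\big)\le C_1\theta E ,
\]
with an absolute constant $C_1\ge2$. Choose $\e$ so small that every $\theta_k\le C_1^{-4}$. Then \eqref{star} gives
\[
\|F\circ\Lambda\|_*\le\theta^{-3}E^{-4}\le(C_1\theta E)^{-4}.
\]
So $(v\circ\Lambda,F\circ\Lambda)\in\CC(C_1\theta E)$. Since $\det\Lambda=1$,
\[
\iint_{\mathcal D(t_0,x_0;\theta\tau)}u^8\le\iint_{\R^{1+3}}v^8=\iint_{\R^{1+3}}(v\circ\Lambda)^8\le\A(C_1\theta E).
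\]
Thus $\Omega_k$ contributes $O(\theta_k^{-4})\,\A(C_1\theta_kE)$.

\smallskip\noindent\emph{Step 4: inactive blocks.}
The inactive indices form $O(E^{10})$ runs of consecutive integers. Let
\[
K=\{t_1\le t\le t_2,\ r\le t+2\}
\]
be contained in the union of the blocks of one run. Then $\|u\|_{L^\infty L^6(K)}\le c_0^{1/6}E^{-3/2}$. Moreover $K$ is a dependence region for its \emph{final} time $t_2$. By \eqref{Str} and \eqref{H2},
\[
\|u\|_{L^4L^{12}(K)}\lesssim E^{1/2}+c_0^{1/6}E^{-3/2}\|u\|_{L^4L^{12}(K)}^4 .
\]
If $c_0$ is small, continuity in $t_1$ gives $\|u\|_{L^4L^{12}(K)}\lesssim E^{1/2}$. Then \eqref{H2} gives $\iint_Ku^8\lesssim1$, uniformly in $t_1$ and $t_2$. So the inactive blocks contribute $O(E^{10})$ in total. This proves \eqref{receq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eucF}]
Choose $p\ge26$ so large that
\[
C_2(1-\e/2)^p+C_2^2C_1^{26}2^{26-p}\le\tfrac12 .
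\]
By Theorem~\ref{qual} there is $C_0\ge2C_2$ such that $\A(E)\le C_0$ for $1\le E\le E_0$. We prove that $\A(E)\le C_0E^p$ for $1\le E\le E_0(1-\e/2)^{-n}$, by induction on $n$.

Let $E\ge E_0$. All the arguments of $\A$ in \eqref{receq} lie in $[1,(1-\e/2)E]$, so the induction hypothesis applies to them. Since $C_1\theta_k\le1/2$,
\[
\sum_k\theta_k^{-4}(C_1\theta_k)^p\le C_1^{26}2^{26-p}\sum_k\theta_k^{22}\le C_2C_1^{26}2^{26-p}.
\]
The right-hand side of \eqref{receq} is therefore at most $\frac12C_0E^p+C_2E^{10}\le C_0E^p$. Take the supremum over $I$ and $(u,F)$.
\end{proof}

\part{Polynomial bounds on hyperbolic space}\label{p:hyp}
From now on implicit constants may depend on $\mu$ and $C_V$. Exponents of $E$ remain absolute.

\section{Local Cauchy theory and bounds on unit time intervals}\label{sec:loc}
Put $m^2=1+\mu\ge0$ and $s=\sinh r$. In polar coordinates about any point, with $\psi=su$, an integration by parts gives
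\begin{equation}\label{norm}
\|\vec u\|_\HH^2=\int_0^\infty\!\!\int_{\Sp^2}\big(\psi_t^2+\psi_r^2+s^{-2}|\nabla_\om\psi|^2+m^2\psi^2\big)\,d\om\,dr .
\end{equation}
Hardy's inequality for $\psi$ then gives $\|u/r\|_{L^2}\le2\|\vec u\|_\HH$, and hence $\|Vu\|_{L^2}\lesssim\|\vec u\|_\HH$. We also use the Sobolev inequality $\|u\|_{L^6}\lesssim\|\vec u\|_\HH$ and the global Strichartz estimate
\begin{equation}\label{StrH}
\|w\|_{X(I)}+\|\vec w\|_{L^\infty(I;\HH)}\lesssim\|\vec w(t_0)\|_\HH+\|w_{tt}-\Delta_{\Hp^3}w+\mu w\|_{N(I)},\qquad t_0\in I .
\end{equation}
For $\mu>-1$ these follow from \cite{AP} and the usual Sobolev embeddings. For $\mu=-1$ they are in \cite[Sections 2 and 3]{Shen}.

The standard contraction argument now gives a unique maximal solution of \eqref{hyp}, with conserved energy. The solution extends past any finite time up to which its $S$ norm is finite. Data in $C_0^\infty$ give smooth solutions with compact spatial support, which we call \emph{classical}.

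Let $U(t)$ be the unitary group on $\HH$ of the free equation $w_{tt}-\Delta_{\Hp^3}w+\mu w=0$. Let $W(t)g$ be the first component of $U(t)(0,g)$. The following lemma is proved in Section~\ref{sec:mor}.

\begin{lem}\label{mor}
Let $u$ be a classical solution of \eqref{hyp} on an interval $I$, with energy at most $E$. Then
\begin{gather}
\int_I\int_{\Hp^3}\big(u^6+(1+r)^{-4}u^2\big)\lesssim E,\label{mor1}\\
\int_{t'\in I,\ t'<t}\ \int_{d(x,y)=t-t'}u(t',y)^6\,d\sigma(y)\,dt'\lesssim E\qquad(t\in I,\ x\in\Hp^3).\label{flux}
\end{gather}
Moreover, for any interval $J$, any $t_0\in J$ and any function $G$,
\begin{equation}\label{kato}
\Big\|\int_JU(-t')(0,G(t'))\,dt'\Big\|_\HH+\Big\|\int_{t_0}^tW(t-t')G(t')\,dt'\Big\|_{X(J)}\lesssim\|(1+r)^2G\|_{L^2_{t,x}(J)}.
\end{equation}
\end{lem}

By \eqref{V} and \eqref{mor1},
\begin{equation}\label{Vu}
\|(1+r)^2Vu\|_{L^2_{t,x}}\lesssim E^{1/2}.
\end{equation}
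Together with \eqref{StrH} and \eqref{kato}, this shows that classical solutions satisfy the hypothesis of Lemma~\ref{up}.

\begin{prop}\label{unit}
There is an absolute constant $\kappa_1$ such that every classical solution with energy at most $E$, where $E\ge1$, is global and satisfies $\|u\|_{X(J)}\lesssim E^{\kappa_1}$ whenever $|J|\le2$.
\end{prop}

\begin{proof}
Let $[0,t^*)$ be contained in the lifespan, and let $\rho\le1/100$ be chosen below.

\smallskip\noindent\emph{Step 1: localization.}
Take a maximal $\rho$-separated set $\{y_j\}\subset\Hp^3$. The balls $B(y_j,\rho)$ cover $\Hp^3$, and the balls $B_j=B(y_j,20\rho)$ have bounded overlap. At time $0$ set
\[
e_j=\int_{B_j}\big(u_t^2+|\nabla u|^2+\rho^{-2}u^2+u^6\big).
\]
In polar coordinates about the origin, $|u_r|\le s^{-1}|\psi_r|+C(1+r^{-1})|u|$. Also $\rho^{-2}\int_{B_j}u^2\lesssim(\int_{B_j}u^6)^{1/3}$. By \eqref{norm} and Hardy's inequality, there is a density $\mathfrak e\ge0$ with $\int\mathfrak e\lesssim E$ and $e_j\lesssim\int_{B_j}\mathfrak e+(\int_{B_j}u^6)^{1/3}$. Hence
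\begin{equation}\label{sumj}
\sum_je_j^3\lesssim E^3 .
\end{equation}

\smallskip\noindent\emph{Step 2: a conformal chart.}
Fix $j$. Use the upper half space model $\{(\xi,z)\in\R^2\times(0,\infty)\}$, with $y_j=(0,1)$. Put
\[
t'=z\sinh t,\qquad x'=(\xi,z\cosh t),\qquad v=u/z .
\]
The Minkowski metric in $(t',x')$ is $z^2$ times the metric of $\R\times\Hp^3$. A direct computation gives $u_{tt}-\Delta_{\Hp^3}u-u=z^3\Box v$, where $\Box$ acts in $(t',x')$. Therefore
\begin{equation}\label{chart}
\Box v+v^5=F_0:=(1-z^2)v^5-z^{-2}(m^2+V)v .
\end{equation}
For $0\le\sigma<\min(t^*,\rho)$ let
\[
K_\sigma=\{t'\ge0,\quad|x'-(0,0,1)|\le8\rho-t',\quad t'\le x_3'\tanh\sigma\}.
\]
The last condition says that $t\le\sigma$, and it describes the past of a spacelike hyperplane. So $K_\sigma$ is a dependence region for $t'=0$. It contains the image of $[0,\sigma]\times B(y_j,\rho)$, and $z=1+O(\rho)$ on it.

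At $t'=0$ we have $(v,\p_{t'}v)=(u/z,u_t/z^2)$. Multiply these data by a cutoff that equals $1$ on the Euclidean ball of radius $8\rho$ about $(0,0,1)$ and is supported in the ball of radius $16\rho$. The truncated data have Euclidean energy $O(e_j)$. By \eqref{sumj}, this is at most $E_1=CE$ for some $C\ge1$.

\smallskip\noindent\emph{Step 3: a bootstrap.}
The function $f(\sigma)=\|v\|_{X(K_\sigma)}$ is continuous, and $f(0)=0$. H\"older's inequality gives $\|g\|_N\lesssim\varrho^2\|g\|_S$ for $g$ supported in a spacetime ball of radius $\varrho$. Hence $\|\Box v\|_{N(K_\sigma)}\lesssim f^5+\rho^2f$.

On $K_\sigma$, $v$ agrees with the solution of the linear equation with the truncated data and source $1_{K_\sigma}\Box v$. So \eqref{Str} and Lemma~\ref{boost}(2) give, for every $\Lambda$,
\begin{equation}\label{boot}
f+|\Lambda|^{-1/2}\|(1_{K_\sigma}v)\circ\Lambda\|_S\lesssim e_j^{1/2}+f^5+\rho^2f .
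\end{equation}
If $\rho$ and $e_j$ are below a small constant $c_1$, continuity gives $f\lesssim e_j^{1/2}$.

For general $j$, let $M=CE_1^{p+5}$ be the bound in Theorem~\ref{eucF}, and suppose that $f(\sigma)\le2M$. Put $F=1_{K_\sigma}F_0$. The set $\Lambda^{-1}K_\sigma$ lies in a ball of radius $O(|\Lambda|\rho)$. By \eqref{chart} and \eqref{boot},
\[
\|F\circ\Lambda\|_N\lesssim\rho\big(|\Lambda|^{1/2}M^5\big)^5+(|\Lambda|\rho)^2|\Lambda|^{1/2}M^5\lesssim\rho\,|\Lambda|^{3}M^{25}.
\]
Choose $\rho=cE_1^{-4}M^{-25}$ with $c$ small. Then $\|F\|_*\le E_1^{-4}$, so Theorem~\ref{eucF} applies to the solution of \eqref{forced} with this $F$ and the truncated data. That solution equals $v$ on $K_\sigma$, by finite speed of propagation. Thus $f(\sigma)\le M$. By continuity this holds for all $\sigma<\min(t^*,\rho)$.

Whether or not $e_j\le c_1$, we have $f^8\lesssim e_j^3M^8$. Summing with \eqref{sumj},
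\[
\int_0^{\min(t^*,\rho)}\!\!\int_{\Hp^3}u^8\lesssim E^3M^8 .
\]
The initial time was arbitrary. So $\int_J\int u^8\lesssim\rho^{-1}E^3M^8$ for every interval $J$ of length at most $2$ in the lifespan. Lemma~\ref{up} now bounds $\|u\|_{X(J)}$ by a fixed power of $E$. In particular the solution is global.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:glob}
Let $u$ be a classical solution with energy at most $E$, where $E\ge1$. We first show that the distant past contributes a bounded function to Duhamel's formula.

\begin{lem}\label{far}
If $0<\delta\le1$ and $0\le t_1\le t-\delta$, then
\[
\Big\|\int_0^{t_1}W(t-t')u^5(t')\,dt'\Big\|_{L^\infty(\Hp^3)}\le\Gamma:=CE^{5/6}\delta^{-1/2}.
\]
\end{lem}

\begin{proof}
Fix $x$ and let $r=d(x,y)$. Let $\phi(t,r)$ be $\sinh r$ times the spherical mean of $W(t)g$ about $x$, extended to an odd function of $r$. It solves $\phi_{tt}-\phi_{rr}+m^2\phi=0$, so in terms of Bessel functions
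\[
\phi(t,r)=\frac12\int_{r-t}^{r+t}J_0\big(m\sqrt{t^2-(r-r')^2}\big)\,\phi_t(0,r')\,dr' .
\]
Since $W(t)g(x)=\phi_r(t,0)$, for $t>0$ we obtain
\[
W(t)g(x)=\frac1{4\pi\sinh t}\int_{r=t}g\,d\sigma-\int_{r<t}\frac{mr}{4\pi\sinh r}\,\frac{J_1(m\sqrt{t^2-r^2})}{\sqrt{t^2-r^2}}\,g(y)\,dy .
\]
By H\"older's inequality and \eqref{flux}, the first term contributes at most
\[
CE^{5/6}\Big(\int_\delta^\infty\sinh^{-4}r\,dr\Big)^{1/6}\lesssim E^{5/6}\delta^{-1/2}.
\]
The kernel of the second term is bounded by $C\frac r{\sinh r}(1+t-r)^{-1}1_{r<t}$, which belongs to $L^6(\R\times\Hp^3)$. By \eqref{mor1}, its contribution is $O(\|u^5\|_{L^{6/5}_{t,x}})=O(E^{5/6})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: classical solutions.}
For $t\ge0$ write
\[
u(t)=w(t)-\int_0^tW(t-t')u^5(t')\,dt',
\]
where $w$ is the free evolution of the data plus the Duhamel integral of $-Vu$. By \eqref{StrH}, \eqref{kato} and \eqref{Vu}, $\|w\|_{L^8_{t,x}([0,\infty))}\lesssim E^{1/2}$.

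Let $M_1=CE^{\kappa_1}\ge1$ be the bound in Proposition~\ref{unit}, and put $a_n=\|u\|_{L^8_{t,x}([n,n+1])}\le M_1$. Let $\delta$ be the reciprocal of an integer, to be chosen. For each $n\ge1$ there is an interval $[t_n-\delta,t_n]\subset[n-1,n]$ on which $\|u\|_{L^8}^8\le\delta a_{n-1}^8$. For $t\in[t_n,n+1]$, Lemma~\ref{far} gives
\[
|u|\le\Gamma+|w|+|y|,\qquad y(t)=\int_{t_n-\delta}^tW(t-t')u^5(t')\,dt' .
\]
At each point, therefore, either $|u|\le2|w|+2|y|$ or $u^8\le4\Gamma^2u^6$. Set
\[
g(t)=\|u\|_{L^8_{t,x}([t_n,t])},\qquad b_n=2\|w\|_{L^8_{t,x}([n-1,n+1])}+\Big(4\Gamma^2\int_{n-1}^{n+1}\!\int_{\Hp^3}u^6\Big)^{1/8}.
\]
Estimating $y$ by \eqref{StrH} and \eqref{H1}, we get, with $C_3\ge1$,
\[
g(t)\le b_n+C_3M_1^3\big(\delta^{1/4}a_{n-1}^2+g(t)^2\big).
\]
Let $\eta=(8C_3M_1^3)^{-1}$, and choose $\delta\simeq M_1^{-32}$ so that $C_3M_1^5\delta^{1/4}\le\eta/4$. Then
\[
g(t)\le b_n+\frac14\min(\eta,a_{n-1})+\frac{g(t)^2}{8\eta}.
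\]
If $b_n\le\eta$, continuity gives $g\le3\eta$ throughout, and hence $a_n\le2b_n+a_{n-1}/2$. If $b_n>\eta$, then $a_n\le M_1\le M_1b_n/\eta$. In both cases
\[
a_n\le CM_1^4b_n+\tfrac12a_{n-1}.
\]
By \eqref{mor1}, $\sum_nb_n^8\lesssim E^4+\Gamma^2E$. Take $\ell^8$ norms over finite ranges of $n$ and absorb the last term. This yields
\[
\|u\|_{L^8_{t,x}([0,\infty))}\lesssim M_1+M_1^4(E^4+\Gamma^2E)^{1/8},
\]
which is at most a constant times a fixed power of $E$. The same holds for negative times. Lemma~\ref{up} gives $\|u\|_{X(\R)}\lesssim E^\kappa$ with $\kappa$ absolute.

\smallskip\noindent\emph{Step 2: general data and scattering.}
Approximate the data in $\HH$ by $C_0^\infty$ data. The corresponding solutions are bounded in $S(\R)$. On a compact interval $I$, apply \eqref{StrH} to their differences, on boundedly many short subintervals where the $S$ norms are small. This shows that they converge in $C(I;\HH)\cap S(I)$. The limit is the solution with the given data, and by Fatou's lemma it inherits the bound on $\|u\|_{S(\R)}$ and \eqref{Vu}. Finally,
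\[
U(-t)\vec u(t)=\vec u(0)-\int_0^tU(-t')\big(0,u^5+Vu\big)(t')\,dt' .
\]
The integral converges in $\HH$ as $t\to\pm\infty$, by $u^5\in N(\R)$, \eqref{kato} and \eqref{Vu}. This is the scattering statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Fix a nonzero smooth function supported in a unit ball. Let $f_1,\dots,f_n$ be translates of it whose centers are more than $2n+2$ apart, and let $u_j$ be the solution with data $(f_j,0)$ at time $j$. Its energy is $O(1)$, so $\|u_j(t)-f_j\|_{L^2}\lesssim|t-j|$. H\"older's inequality on the support of $f_j$ then gives $\|u_j\|_{S([j,j+1])}\gtrsim1$.

The $u_j$ have disjoint supports for $0\le t\le n+1$. On that interval their sum $u$ is therefore a solution, with energy $O(n)$ and $\|u\|_S^5\gtrsim n$.
\end{proof}

\section{Morawetz, flux and local energy decay estimates}\label{sec:mor}
\begin{proof}[Proof of Lemma~\ref{mor}]
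In polar coordinates about any point, $\psi=su$ vanishes at $r=0$ and solves
\begin{equation}\label{psi}
\psi_{tt}-\psi_{rr}-s^{-2}\Delta_{\Sp^2}\psi+(m^2+V)\psi+s^{-4}\psi^5=0 .
\end{equation}
All integrals below are taken with respect to $dr\,d\om$.

\smallskip\noindent\emph{Step 1: the flux.}
Center the coordinates at $x$. By \eqref{norm}, the energy is the integral of the nonnegative density
\[
\tfrac12\big(\psi_t^2+\psi_r^2+s^{-2}|\nabla_\om\psi|^2+(m^2+V)\psi^2\big)+\tfrac16s^{-4}\psi^6 .
\]
Its flux through the cone $r=t-t'$ is the same expression with $\psi_t^2+\psi_r^2$ replaced by $(\psi_t-\psi_r)^2$. The total flux is at most $E$. Since $s^{-4}\psi^6=s^2u^6$, this proves \eqref{flux}.

\smallskip\noindent\emph{Step 2: the Morawetz estimate.}
Now center the coordinates at the origin. Multiply \eqref{psi} by $h\psi_r+\frac12h'\psi$, where $h=2-(1+r)^{-1}$. Integration by parts gives
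\begin{align*}
-\frac d{dt}\int\psi_t\Big(h\psi_r+\frac{h'}2\psi\Big)={}&2\pi u(t,0)^2+\int\Big(h'\psi_r^2-\frac{h'''}4\psi^2-\frac h2V_r\psi^2\Big)\\
&+\int\Big(h\coth r\,\frac{|\nabla_\om\psi|^2}{s^2}+\frac{2h\coth r+h'}3\,\frac{\psi^6}{s^4}\Big).
\end{align*}
Here $h\ge1$, $h'=(1+r)^{-2}$ and $h'''/4=\frac32(1+r)^{-4}$. The identity $\int(1+r)^{-4}\psi^2=\frac23\int(1+r)^{-3}\psi\psi_r$ and Cauchy--Schwarz give
\[
\int(1+r)^{-4}\psi^2\le\frac49\int(1+r)^{-2}\psi_r^2 .
\]
So the first two terms under the first integral on the right contribute at least $\frac13\int(1+r)^{-2}\psi_r^2$. The third is nonnegative by \eqref{V}. The integral being differentiated on the left is $O(E)$, by Hardy's inequality. Hence
\begin{equation}\label{mor2}
\int_I\int\Big(\frac{\psi_r^2}{(1+r)^2}+\frac{\psi^2}{(1+r)^4}+\frac{|\nabla_\om\psi|^2}{s^2}+\frac{\psi^6}{s^4}\Big)dt\lesssim E,
\end{equation}
which contains \eqref{mor1}.

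\smallskip\noindent\emph{Step 3: local energy decay for free waves.}
Let $w$ be a free wave with $C_0^\infty$ data, and now put $\psi=sw$. Step 2 applies without the potential and the nonlinearity. It gives \eqref{mor2} without the last term, with $\|\vec w(0)\|_\HH^2$ in place of $E$. Multiplying the equation for $\psi$ by $(1+r)^{-4}\psi$, we find
\[
\int\frac{\psi_t^2}{(1+r)^4}=\frac d{dt}\int\frac{\psi\psi_t}{(1+r)^4}+\int\Big(\frac{\psi_r^2+s^{-2}|\nabla_\om\psi|^2+m^2\psi^2}{(1+r)^4}-\frac{4\psi\psi_r}{(1+r)^5}\Big).
\]
Integrate in time and use \eqref{mor2} and Hardy's inequality. The result is
\[
\|(1+r)^{-2}w_t\|_{L^2(\R\times\Hp^3)}\lesssim\|\vec w(0)\|_\HH .
\]
Since $\langle U(-t')(0,G),\vec w(0)\rangle_\HH=\langle G,w_t(t')\rangle_{L^2}$, duality bounds the first term in \eqref{kato}. By \eqref{StrH}, the same bound holds for $\|\int_JW(t-t')G(t')\,dt'\|_X$. All time exponents in $X$ exceed $2$, so the Christ--Kiselev lemma \cite{CK} gives the bound for the retarded integral.
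\end{proof}

\end{document}
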